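\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheoremstyle{repeat}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3, repeated}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newtheorem{claim}{Claim}[theo]
\theoremstyle{definition}
\newtheorem{question}[theo]{Question}
\newtheorem{exams}[theo]{Examples}
\newtheorem{defi}[theo]{Definition}
\newtheorem{conv}[theo]{Convention}
\newtheorem{constr}[theo]{Construction}
\theoremstyle{repeat}
\newtheorem*{repeated-theorem}{Repeat}

\newcommand\Set{\operatorname{\bf Set}}
\newcommand\Add{\operatorname{Add}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\LS{\operatorname{LS}}
\newcommand\K{\mathbf{K}}
\newcommand\cc{\mathcal{C}}
\newcommand\cl{\mathcal{L}}
\newcommand\cp{\mathcal{P}}
\newcommand\cv{\mathcal{V}}
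\newcommand\lek{\leq_{\K}}
\newcommand\rest{{\upharpoonright}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\setlist[enumerate]{label=(\roman*)}

\title[Categoricity and the main gap for modules]{Categoricity and the main gap in abstract elementary classes of modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shelah's categoricity conjecture, with the conjectured threshold $\beth_{(2^{\LS(\K)})^+}$, for every abstract elementary class $\K$ of modules. It follows from a main gap theorem: either $\K$ has $2^\lambda$ models in every large regular cardinal $\lambda$, or every model is the direct sum of a module of bounded size and of modules of bounded size with local endomorphism rings. We work in ZFC and do not assume amalgamation, tameness or any algebraic closure property. We also prove the categoricity conjecture for abstract elementary classes in every presheaf category whose pure monomorphisms are cofibrantly generated. As a further application, abstract elementary classes of modules with pure embeddings are stable whenever they are closed under finite direct sums.
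\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Purity is what makes the model theory of modules tractable. In first-order logic it leads to stability and to a computation of the number of uncountable models of a complete theory \cite{Z, Pr}. In categorical terms, the pure monomorphisms of modules are cofibrantly generated and carry a stable independence relation \cite{LPRV}. Cox, Feigert, Kamsma, Mazari-Armida and Rosick\'y \cite{CFKMR} determined when the same happens in a presheaf category $\Set^\cc$. It does exactly when $\cc$ is \emph{locally linearly preordered}, meaning that of any two arrows with a common domain, one factors through the other.

These results concern the class of all modules or of all presheaves. Stable independence was invented in order to count and classify models, and one would like to know whether this can be done for an arbitrary abstract elementary class (AEC) inside these categories. There are two standard test problems \cite{Sh09, Bal}. The first is \emph{Shelah's categoricity conjecture}. Write $h(\mu) = \beth_{(2^\mu)^+}$. The conjecture says that an AEC $\K$ that is categorical in one cardinal $\lambda \geq h(\LS(\K))$ is categorical in all such cardinals. The second is to extend Shelah's \emph{main gap} \cite{Sh90}: a class should either have the maximal number of models or admit a structure theory.

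The general categoricity transfers known to us need extra hypotheses, such as amalgamation and tameness \cite{GV}, universality \cite{Va} or large cardinals \cite{SVa}, or they address the eventual form of the conjecture, in which the threshold is not prescribed (see also the preprint \cite{Es}). Beyond first-order logic, main gap theorems have been proved under strong assumptions such as excellence \cite{GH}. For modules, Mazari-Armida \cite{M2} verified the categoricity conjecture in several particular classes. Trlifaj \cite{Tr} proved it for AECs of roots of Ext, and \v{S}aroch and Trlifaj \cite{ST} proved a version for all deconstructible classes. These are the closest earlier results. They use closure properties, such as closure under direct sums and transfinite extensions, which a general AEC of modules does not have. In fact, such an AEC need not even be stable, as Paolini and Shelah \cite{PS} showed in answer to a question of Mazari-Armida \cite{M1}.

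Our aim is to treat both test problems for all AECs of modules. The key observation is that a sufficiently pure monomorphism cannot be told apart from a split one by infinitary formulas of bounded rank. As a result, every AEC of modules with large models is closed under enough direct sums for algebraic decomposition theory to apply.

\textbf{Main results.} By an \emph{AEC of modules} we mean an AEC in the signature of left $R$-modules, for some ring $R$, whose members are modules. Its strong substructure relation is arbitrary. An \emph{AEC of presheaves} on $\cc$ is defined in the same way. We write $I(\K,\lambda)$ for the number of isomorphism types of models of cardinality $\lambda$.

\begin{theo}
\label{categoricity}
Let $\K$ be an AEC of modules, or an AEC of presheaves on a small locally linearly preordered category. If $\K$ is categorical in some $\lambda \geq h(\LS(\K))$ then it is categorical in every $\lambda \geq h(\LS(\K))$.
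\end{theo}

For a sentence of $L_{\omega_1,\omega}$ we obtain the classically conjectured threshold $\beth_{\omega_1}$ (Examples \ref{thresholds}). In the case of modules, Theorem \ref{categoricity} comes from the following dichotomy.

\begin{theo}
\label{gap-simplified}
Let $\K$ be an AEC of modules. There is a cardinal $\chi < h(\LS(\K))$ such that exactly one of the following holds.
\begin{enumerate}
\item Every $M \in \K$ has the form $A \oplus \bigoplus_{i \in I} V_i$, where $A$ and all $V_i$ have cardinality at most $\chi$ and each $V_i$ has a local endomorphism ring. Moreover, $I(\K,\aleph_\alpha) \leq (|\alpha|+2)^\chi$ for all $\alpha$.
\item We have $I(\K,\lambda) = 2^\lambda$ for all regular $\lambda > \chi^+$, and $I(\K,\lambda) \geq 2^{<\lambda}$ for all singular $\lambda > \chi^+$.
\end{enumerate}
\end{theo}

The full statement is Theorem \ref{gap}. In case (i) we also give complete invariants for the large models (Theorem \ref{invariants}). In both cases $I(\K,\lambda)$ is non-decreasing from $h(\LS(\K))$ onwards, which is the analogue of Morley's conjecture. We do not determine the exact value at singular cardinals in case (ii), see Question \ref{singular}.

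The same method gives a positive answer to Mazari-Armida's question under one mild assumption. Other sufficient conditions for stability can be found in \cite{M1, PS, Cox, BM}.

\begin{coro}
\label{stability}
Let $\K$ be an AEC of modules whose strong substructure relation is purity. If $\K$ is closed under finite direct sums then it is stable.
\end{coro}

\textbf{Overview and proof strategy.} In Section \ref{sec:rank} we show that every AEC is invariant under a back-and-forth equivalence of some rank below $(2^{\LS(\K)})^+$. This bound is the source of the threshold. In Section \ref{sec:splitting} we prove that $M$ is equivalent to $A \oplus M/A$ whenever $A$ is sufficiently pure in $M$. For a suitable $A$ of bounded size, we can therefore add copies of $M/A$ to $A$ without leaving the class. The dividing line is whether direct summands of the modules that can be added in this way are closed under unions of chains. If they are not, we code stationary sets into models (Section \ref{sec:bad}). If they are, every model decomposes (Section \ref{sec:decomposing}). Section \ref{sec:presheaves} deals with presheaves, where the connected components studied in \cite{CFKMR} take the place of direct summands. The main results are assembled in Section \ref{sec:classification}.

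\section{Preliminaries}
We refer to \cite{Bal} for abstract elementary classes and to \cite{AF} for modules. Signatures are finitary and may be many-sorted.

\subsection{Abstract elementary classes}
\begin{defi}
An \emph{abstract elementary class} is a class $\K$ of structures in a signature $L$, together with a partial order $\lek$ refining the substructure relation. Both are invariant under isomorphism, and the following hold.
\begin{enumerate}
\item (Coherence) If $A \subseteq B$, $A \lek C$ and $B \lek C$ then $A \lek B$.
\item (Unions) The union $M$ of a $\lek$-directed family $(M_i)_{i \in I}$ is in $\K$, and $M_i \lek M$ for all $i$. If $M_i \lek N$ for all $i$ then $M \lek N$.
\item (L\"owenheim--Skolem) There is a cardinal $\mu \geq |L| + \aleph_0$ such that every subset $X$ of any $M \in \K$ is contained in some $A \lek M$ with $|A| \leq |X| + \mu$. The least such $\mu$ is $\LS(\K)$.
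\end{enumerate}
\end{defi}
Axiom (ii) is usually stated for chains, which is equivalent. Throughout, $\K$ is an AEC and $\mu = \LS(\K)$. In particular $|R| \leq \mu$ in the case of $R$-modules. Note that $\beth_\alpha(\mu) < h(\mu)$ for all $\alpha < (2^\mu)^+$.

\subsection{Back-and-forth equivalence}
A tuple is \emph{short} if its length is less than $\mu^+$.
\begin{defi}
Let $a$ and $b$ be short tuples of the same length in $L$-structures $M$ and $N$. By recursion on $\alpha$, we write $(M,a) \equiv_\alpha (N,b)$ if:
\begin{itemize}
\item $a$ and $b$ satisfy the same atomic formulas;
\item for every $\gamma < \alpha$ and every short $c$ in $M$ there is $d$ in $N$ with $(M,ac) \equiv_\gamma (N,bd)$, and the same holds with $M$ and $N$ interchanged.
\end{itemize}
For empty tuples we write $M \equiv_\alpha N$. We write $M \prec_\alpha N$ if $M$ is a substructure of $N$ and $(M,a) \equiv_\alpha (N,a)$ for all short $a$ in $M$.
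\end{defi}
The relation $\equiv_\alpha$ is an equivalence relation that passes to subtuples and gets finer as $\alpha$ grows. It preserves the formulas of $L_{\infty,\mu^+}$ of quantifier rank at most $\alpha$.

\begin{lemma}
\label{bf}
The following hold for every ordinal $\alpha$, where (ii) and (iii) concern modules.
\begin{enumerate}
\item The relation $\equiv_\alpha$ has at most $\beth_{\alpha+1}(\mu)$ classes.
\item If $(M,a) \equiv_\alpha (M',a')$ and $(N,b) \equiv_\alpha (N',b')$, with all four tuples of the same length, then $(M \oplus N, a+b) \equiv_\alpha (M' \oplus N', a'+b')$.
\item Let $D$ be a set of modules and let $\kappa_V, \kappa'_V > \mu$ for $V \in D$. Then for every module $A$ we have $A \oplus \bigoplus_{V \in D} V^{(\kappa_V)} \equiv_\alpha A \oplus \bigoplus_{V \in D} V^{(\kappa'_V)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each item is an induction on $\alpha$. For (i), the class of $(M,a)$ is determined by the atomic type of $a$ and the sets of $\equiv_\gamma$-classes of its extensions, for $\gamma < \alpha$. For (ii), answer in each coordinate separately. For (iii), use the partial isomorphisms given by the identity on $A$ and a matching of at most $\mu$ summands with copies of the same modules on the other side. Such a matching can be extended to cover any short tuple on either side.
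\end{proof}

\subsection{Pure monomorphisms and direct summands}
\begin{defi}
\label{pure}
Let $\nu \geq \mu$. A submodule $A \subseteq B$ is \emph{$\nu^+$-pure} if it satisfies the following equivalent conditions.
\begin{enumerate}[label=(\alph*)]
\item Every homomorphism $X \to B/A$ with $|X| \leq \nu$ lifts to $B$.
\item For every submodule $X \subseteq B$ with $|X| \leq \nu$ there is a homomorphism $r: X \to A$ that is the identity on $X \cap A$.
\end{enumerate}
\end{defi}
Writing $\pi: B \to B/A$ for the quotient map, the formula $r = 1 - s\pi$ matches the maps $r$ in (b) with the liftings $s$ of the inclusion $\pi(X) \subseteq B/A$. This gives the equivalence. Ordinary purity is condition (a) for finitely presented $X$.

\begin{lemma}
\label{pure-facts}
Let $A \subseteq B \subseteq C$ be modules, and read ``pure'' as ``$\nu^+$-pure''.
\begin{enumerate}
\item If $A$ is pure in $B$ and $B$ is pure in $C$ then $A$ is pure in $C$. If $A$ is pure in $C$ then it is pure in $B$.
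\item If $A$ is pure in $C$ and $B/A$ is pure in $C/A$ then $B$ is pure in $C$.
\item If $A$ is pure in $B$, and $B/A$ is a direct summand of a direct sum of modules of cardinality at most $\nu$, then $A$ is a direct summand of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (i) is immediate from (b), and items (ii) and (iii) from (a).
\end{proof}
Items (i) and (ii) also hold for ordinary purity.

We will often need a substructure of bounded size with several properties at once. A \emph{$\nu$-condition} on a structure $M$ is a function $g$ that assigns to each $X \subseteq M$ with $|X| \leq \nu$ a subset $g(X) \subseteq M$ with $|g(X)| \leq 2^\nu$. A substructure $A$ \emph{meets} $g$ if $g(X) \subseteq A$ for all such $X \subseteq A$.

\begin{lemma}
\label{closing}
Let $\nu \geq \mu$. Given at most $2^\nu$ many $\nu$-conditions on $M$, every subset of cardinality at most $2^\nu$ is contained in a substructure $A$ of cardinality at most $2^\nu$ that meets them all. For any substructure $W \subseteq M$, each of the following can be ensured by a $\nu$-condition:
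\begin{enumerate}
\item $A \cap W \prec_\alpha W$, provided that $\beth_\alpha(\mu) \leq \nu$;
\item $A \cap W$ is $\nu^+$-pure in $W$, in the case of modules.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first statement, close off in $\nu^+$ steps, using $(2^\nu)^\nu = 2^\nu$.

For (i), given a short $a$ in $X \cap W$ and $\gamma < \alpha$, put into $g(X)$ one tuple $c$ from $W$ for each possible $\equiv_\gamma$-class of $(W,ac)$. This is a $\nu$-condition by Lemma \ref{bf}(i). If $A$ meets it then $A \cap W \prec_\gamma W$ by induction on $\gamma \leq \alpha$.

For (ii), given a submodule $X \subseteq W$, consider the submodules $Y$ with $X \subseteq Y \subseteq W$ and $|Y| \leq \nu$. Put into $g(X)$ one of each isomorphism type over $X$. If $A$ meets $g$ then every submodule $Y \subseteq W$ with $|Y| \leq \nu$ is isomorphic over $Y \cap A$ to a submodule of $A \cap W$, which gives Definition \ref{pure}(b).
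\end{proof}

We write $\Add(Q)$ for the class of modules isomorphic to direct summands of direct sums of copies of $Q$. We use three results from decomposition theory.
\begin{fact}
\label{decomposition-facts}
The following hold over any ring.
\begin{enumerate}
\item (Kaplansky, Walker \cite[Theorem 26.1]{AF}) Let $\nu$ be infinite. A direct summand of a direct sum of $\nu$-generated modules is a direct sum of $\nu$-generated modules.
\item (Azumaya \cite[Theorem 12.6]{AF}) In a direct sum of modules with local endomorphism rings, the multiplicity of each isomorphism type of summand is an isomorphism invariant of the sum.
\item (G\'omez Pardo and Guil Asensio \cite{GG}, see also \cite[Section 1]{AS}) Suppose that for every cardinal $\kappa$, every directed union of direct summands of $U^{(\kappa)}$ is a direct summand. Then $U$ is a direct sum of modules with local endomorphism rings.
\end{enumerate}
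\end{fact}
The sources for (iii) only require the hypothesis for \emph{local direct summands}. These are internal direct sums whose finite subsums are direct summands, so they are particular directed unions of direct summands.

\section{The rank of an abstract elementary class}
\label{sec:rank}
Kueker \cite{Ku} proved that $\K$ is closed under $L_{\infty,\mu^+}$-equivalence, and Shelah and Villaveces \cite{SVi} axiomatised $\K$ by a single infinitary sentence. We need a version of these results with a specific bound on the quantifier rank. In this section $\K$ is an arbitrary AEC.

\begin{defi}
\label{rank}
An ordinal $\beta$ is \emph{a rank for $\K$} if:
\begin{enumerate}
\item whenever $M \in \K$ and $M \equiv_\beta N$ we have $N \in \K$;
\item whenever $M, N \in \K$ and $M \prec_\beta N$ we have $M \lek N$.
\end{enumerate}
\end{defi}

\begin{theo}
\label{rank-exists}
There is a rank $\beta < (2^\mu)^+$ for $\K$.
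\end{theo}
\begin{proof}
Call a set or structure \emph{small} if it has cardinality at most $\mu$. By recursion on $\alpha$, let $\cp_\alpha$ be the class of pairs $(A,B)$ of small members of $\K$ such that $A \subseteq B$ and for each $\gamma < \alpha$ there is $C$ with $A \lek C$ and $(B,C) \in \cp_\gamma$. These classes decrease with $\alpha$ and are closed under isomorphism. There are at most $2^\mu$ isomorphism types of pairs, so $\cp_\rho = \cp_{\rho+1}$ for some $\rho < (2^\mu)^+$. We then have
\begin{equation}
\label{rho}
(A,B) \in \cp_\rho \implies A \lek B.
\end{equation}
Indeed, starting with $A_0 = A$ and $A_1 = B$, we can choose $A_n$ such that $(A_n, A_{n+1}) \in \cp_\rho$ and $A_n \lek A_{n+2}$ for all $n < \omega$. The even and the odd terms form two $\lek$-chains with the same union, so $A \lek B$ by coherence.

We show that $\beta = \rho + 3$ is a rank for any $\rho$ that satisfies \eqref{rho}. A function $f$ from a small substructure of $M$ to $N$ is an \emph{$\alpha$-map} if $(M,a) \equiv_\alpha (N,f(a))$, where $a$ enumerates its domain. In particular, $f$ is an embedding.

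\begin{claim}
\label{rank-claim}
Let $M, N \in \K$ and let $A \lek M$ be small.
\begin{enumerate}
\item If $A \subseteq B \subseteq M$ and $f: B \to N$ is an $\alpha$-map with $f(B) \lek N$, then $(A,B) \in \cp_\alpha$.
\item If $f: A \to N$ is a $(\rho+1)$-map then $f(A) \lek N$.
\end{enumerate}
\end{claim}
\begin{proof}
We prove (i) by induction on $\alpha$, for all $M$, $N$ and $A$ at once. We have $B \in \K$ because $B \cong f(B)$. Given $\gamma < \alpha$, take a small $C \lek M$ containing $B$ and extend $f$ to a $\gamma$-map $g: C \to N$. By coherence $A \lek C$. The induction hypothesis applies to $f(B) \subseteq g(C) \subseteq N$ and $g^{-1}$, and gives $(f(B), g(C)) \in \cp_\gamma$. So $(B,C) \in \cp_\gamma$, as required.

For (ii), take a small $B' \lek N$ containing $f(A)$ and extend $f$ to a $\rho$-map $g: B \to N$ with image $B'$. By (i) and \eqref{rho} we get $A \lek B$. Hence $f(A) \lek B' \lek N$.
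\end{proof}

Suppose that $M, N \in \K$ and $M \prec_\beta N$. By Claim \ref{rank-claim}(ii), every small $A \lek M$ satisfies $A \lek N$. Since $M$ is the $\lek$-directed union of these $A$, we get $M \lek N$.

Now suppose that $M \in \K$ and $M \equiv_\beta N$. Let $\mathcal S$ be the set of images $f(A)$, where $A \lek M$ is small and $f: A \to N$ is a $(\rho+1)$-map. Any short $x$ in $N$ lies in a member of $\mathcal S$. To see this, find $x'$ with $(M,x') \equiv_{\rho+2} (N,x)$, take a small $A \lek M$ containing $x'$, and extend $x' \mapsto x$ to a $(\rho+1)$-map on $A$. So $\mathcal S$ is directed under inclusion and has union $N$. If $f(A) \subseteq f'(A')$ are in $\mathcal S$ then $f'^{-1}f: A \to M$ is a $(\rho+1)$-map. By Claim \ref{rank-claim}(ii) and coherence, $f'^{-1}f(A) \lek A'$, and so $f(A) \lek f'(A')$. Thus $\mathcal S$ is $\lek$-directed and $N \in \K$.
\end{proof}

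\begin{conv}
\label{cardinals}
From now on we fix a rank $\beta < (2^\mu)^+$ for $\K$, and we set
\[
\theta = \beth_{\beta+1}(\mu) \qquad \text{and} \qquad \chi = 2^\theta.
\]
So $\chi < h(\mu)$. Lemma \ref{closing} gives $\prec_\beta$-substructures of cardinality at most $\theta$ if we take $\nu = \beth_\beta(\mu)$, and of cardinality at most $\chi$ if we take $\nu = \theta$.
\end{conv}

\section{Splitting pure monomorphisms}
\label{sec:splitting}
In Sections \ref{sec:splitting}--\ref{sec:decomposing}, $\K$ is an AEC of modules. A classical theorem of Sabbagh says that $B$ is elementarily equivalent to $A \oplus B/A$ when $A$ is pure in $B$ (see \cite[Chapter 2]{Pr}). Our main tool is an infinitary version of it. For a different approach to the infinitary logic of modules, through quantifier elimination, see \cite{Sh12}.

\begin{theo}
\label{splitting}
Let $A \subseteq B$ be $\beth_\alpha(\mu)^+$-pure. Then $(B,a) \equiv_\alpha (A \oplus B/A, a)$ for every short tuple $a$ in $A$.
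\end{theo}
\begin{proof}
Write $U = B/A$ and let $\pi: B \to U$ be the quotient map. A \emph{section} on a submodule $X \subseteq U$ is a homomorphism $s: X \to B$ such that $\pi s$ is the inclusion. For $\nu \geq \mu$, call $s$ \emph{$\nu$-extendable} if $|X| \leq \mu$ and $s$ extends to a section on every submodule $Z$ with $X \subseteq Z \subseteq U$ and $|Z| \leq \nu$.

\begin{claim}
\label{extendable}
Let $s$ be a $2^\nu$-extendable section on $X$, and let $X \subseteq Y \subseteq U$ with $|Y| \leq \mu$. Then $s$ extends to a $\nu$-extendable section on $Y$.
\end{claim}
\begin{proof}
For $Y \subseteq Z \subseteq U$ with $|Z| \leq 2^\nu$, let $E_Z$ be the set of restrictions to $Y$ of the sections on $Z$ that extend $s$. It is nonempty, and it shrinks as $Z$ grows. Moreover, it is a coset in $\Hom(Y,B)$ of the group
\[
G_Z = \{ k \rest Y : k \in \Hom(Z,A) \text{ and } k \rest X = 0 \}.
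\]
This group depends only on the isomorphism type of $Z$ over $Y$. So there are submodules $Z_i \supseteq Y$ of cardinality at most $\nu$, for $i < 2^\nu$, such that every $G_Z$ with $|Z| \leq \nu$ is equal to some $G_{Z_i}$. Let $Z^* = \sum_i Z_i$ and pick $t \in E_{Z^*}$.

Let $Z \supseteq Y$ have cardinality at most $\nu$, and choose $i$ with $G_Z = G_{Z_i}$. Then $E_Z$ and $E_{Z_i}$ are cosets of the same group, and both contain the nonempty set $E_{Z+Z_i}$. So they are equal, and $t \in E_{Z^*} \subseteq E_{Z_i} = E_Z$. Hence $t$ is $\nu$-extendable.
\end{proof}

A section $s$ on $X$ gives an isomorphism $\varphi_s: A \oplus X \to \pi^{-1}(X)$, namely $(a,x) \mapsto a + s(x)$. We prove by induction on $\gamma$ that if $s$ is $\beth_\gamma(\mu)$-extendable and $c$ is a short tuple in $A \oplus X$, then
\[
(A \oplus U, c) \equiv_\gamma (B, \varphi_s(c)).
\]
Atomic formulas agree because $\varphi_s$ is an isomorphism between submodules. Let $\delta < \gamma$ and let a short tuple in $A \oplus U$ or in $B$ be given. Choose $Y \supseteq X$ of cardinality at most $\mu$ that contains the image of this tuple in $U$. Since $2^{\beth_\delta(\mu)} \leq \beth_\gamma(\mu)$, Claim \ref{extendable} extends $s$ to a $\beth_\delta(\mu)$-extendable section $t$ on $Y$. Then $\varphi_t$ extends $\varphi_s$ and has the given tuple in its domain or its image, respectively. The induction hypothesis for $t$ completes the step.

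By purity, the section on the zero submodule is $\beth_\alpha(\mu)$-extendable. The theorem follows.
\end{proof}

The next definition is modelled on the unlimited part of a first-order theory of modules \cite[Chapter 4]{Pr}.

\begin{defi}
A module $A$ \emph{absorbs} a module $U$ if $A \prec_\beta A \oplus U$. We let $Q_A$ be the direct sum of one copy of each module of cardinality at most $\theta$ that is absorbed by $A$. Note that $|Q_A| \leq \chi$.
\end{defi}

\begin{lemma}
\label{base}
Every $M \in \K$ has a $\theta^+$-pure submodule $A \in \K$ with $|A| \leq \chi$ such that each subset of $M/A$ of cardinality at most $\theta$ is contained in a submodule that belongs to $\Add(Q_A)$.
\end{lemma}
\begin{proof}
By Lemma \ref{closing} there is a $\theta^+$-pure $A \prec_\beta M$ with $|A| \leq \chi$. Then $A \in \K$. For short $a$ in $A$, Theorem \ref{splitting} gives
\[
(A,a) \equiv_\beta (M,a) \equiv_\beta (A \oplus M/A, a).
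\]
So $A$ absorbs $M/A$. Any subset of $M/A$ of cardinality at most $\theta$ is contained in some $V \prec_\beta M/A$ with $|V| \leq \theta$. By Lemma \ref{bf}(ii), $A$ absorbs $V$ as well. Hence $V \in \Add(Q_A)$.
\end{proof}

Conversely, absorbed modules can be used to build new members of $\K$.

\begin{lemma}
\label{building}
Let $A \in \K$, let $Q = Q_A$ and let $\lambda \geq \chi$. Let $N$ be a module with $|N| \leq \lambda$, and let $I$ be a nonempty set with $|I| \leq \lambda$. Suppose that $N$ is the union of direct summands $N_w \in \Add(Q)$, indexed by the finite subsets $w \subseteq I$, such that $N_v \subseteq N_w$ whenever $v \subseteq w$. Then $A \oplus N \oplus Q^{(\lambda)} \in \K$.
\end{lemma}
\begin{proof}
If $A$ absorbs $U$ then so does $A \oplus V$ for any $V$, by Lemma \ref{bf}(ii). So for a family $(U_j)_{j \in J}$ of modules absorbed by $A$, the modules $A \oplus \bigoplus_{j \in u} U_j$ with $u \subseteq J$ finite form a $\lek$-directed family. By the axiom on unions,
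\[
A \oplus \bigoplus_{j \in J'} U_j \lek A \oplus \bigoplus_{j \in J} U_j
\]
for every $J' \subseteq J$. In particular $A \oplus G \lek A \oplus G \oplus G$, where $G = Q^{(\lambda)}$.

Any $C \in \Add(Q)$ with $|C| \leq \lambda$ is isomorphic to a direct summand of $G \cong G^{(\omega)}$. So $C \oplus G \cong G$ by Eilenberg's swindle. For nonempty finite $w \subseteq I$, set $M_w = A \oplus N_w \oplus G^{(w)}$. If $\emptyset \neq v \subsetneq w$ then $N_w = N_v \oplus C$ for some $C \in \Add(Q)$, and both $N_v \oplus G^{(v)}$ and $C \oplus G^{(w \setminus v)}$ are isomorphic to $G$. So the inclusion $M_v \subseteq M_w$ is isomorphic to $A \oplus G \subseteq A \oplus G \oplus G$. The $M_w$ thus form a $\lek$-directed family, and their union is $A \oplus N \oplus G^{(I)} \cong A \oplus N \oplus Q^{(\lambda)}$.
\end{proof}

\section{Bad chains}
\label{sec:bad}
We now isolate the configuration that is responsible for having many models.

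\begin{defi}
A \emph{bad chain} in a module $F$ is a continuous increasing chain $(X_j)_{j < \sigma}$ of direct summands of $F$, with $\sigma$ an infinite regular cardinal and $X_0 = 0$, whose union is not a direct summand of $F$.

We say that \emph{$\K$ has a bad chain} if there are $A \in \K$ and $F \in \Add(Q_A)$, both of cardinality at most $\chi$, such that $F$ contains a bad chain.
\end{defi}

\begin{theo}
\label{many-models}
If $\K$ has a bad chain then $I(\K,\lambda) \geq 2^\kappa$ whenever $\lambda \geq \kappa > \chi^+$ and $\kappa$ is regular.
\end{theo}

The proof follows Shelah's method of coding stationary sets by ladder systems, in the form used for almost free modules and tree modules \cite{EM, AST}. Since $\sigma$ may be uncountable, we need ladders with few initial segments. They are provided by Shelah's theorem that the approachability ideal contains stationary sets.

\begin{fact}[{\cite[Section 1]{Sh93}, see also \cite[Section 3]{Ei}}]
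\label{ladders}
Let $\sigma$ and $\kappa$ be infinite regular cardinals with $\sigma^+ < \kappa$. There are a stationary set $E \subseteq \kappa$, strictly increasing cofinal maps $\eta_\delta: \sigma \to \delta$ for $\delta \in E$, and a list $(t_\xi)_{\xi < \kappa}$ of sequences in $\kappa$ of length less than $\sigma$, such that for all $\delta \in E$ and $j < \sigma$ we have $\eta_\delta \rest j = t_\xi$ for some $\xi < \delta$.
\end{fact}

\begin{constr}
\label{construction}
Fix $A$, $F$ and $(X_j)_{j < \sigma}$ witnessing that $\K$ has a bad chain, and write $Q = Q_A$. The chain is not eventually constant, so $\sigma \leq |F| \leq \chi$. Let $X = X_\sigma$ be its union. For $j < \sigma$, choose a retraction $r_j: F \to X_j$ and a complement $Y_j$ of $X_j$ in $X_{j+1}$. Then $Y_j \in \Add(Q)$, and $X_j = \bigoplus_{i<j} Y_i$ for all $j \leq \sigma$.

Fix a regular $\kappa > \chi^+$ and data as in Fact \ref{ladders}. For $\alpha \leq \kappa$, let $T_\alpha$ be the set of initial segments of successor length of the sequences $t_\xi$ with $\xi < \alpha$. Write $T = T_\kappa$. A \emph{subtree} is a subset of $T$ that is closed under initial segments of successor length. A sequence \emph{runs through} a subtree if all its initial segments of successor length lie in that subtree. So $\eta_\delta$ runs through $T_\delta$.

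For $t \in T$ of length $i+1$, let $Y_t$ be a copy of $Y_i$, and set $B = \bigoplus_{t \in T} Y_t$. A sequence $s$ of length $j \leq \sigma$ that runs through $T$ gives an embedding $e_s: X_j \to B$, which sends each $Y_i$ onto its copy $Y_{s \rest (i+1)}$.

For $S \subseteq E$, take a copy $F_\delta$ of $F$ for each $\delta \in S$, and write $x_\delta$ for the copy of $x \in F$. We define
\[
N_S = \Big( B \oplus \bigoplus_{\delta \in S} F_\delta \Big) \Big/ \big\langle e_{\eta_\delta}(x) - x_\delta : \delta \in S,\ x \in X \big\rangle.
\]
This is a pushout of the inclusion $X^{(S)} \subseteq F^{(S)}$. As each $e_{\eta_\delta}$ is injective, the modules $B$, $F_\delta$ for $\delta \in S$, and $N_{S'}$ for $S' \subseteq S$ all embed in $N_S$, and we view them as submodules. For a subtree $T'$, let $N_S(T')$ be the sum of the $Y_t$ with $t \in T'$ and of the $F_\delta$ such that $\delta \in S$ and $\eta_\delta$ runs through $T'$.
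\end{constr}

\begin{lemma}
\label{retraction}
For every subtree $T'$, the module $N_S(T')$ is a direct summand of $N_S$.
\end{lemma}
\begin{proof}
We define a retraction $p$. It is the identity on $Y_t$ for $t \in T'$, and on $F_\delta$ if $\eta_\delta$ runs through $T'$. The other two cases are as follows.
\begin{itemize}
\item Let $t \in T \setminus T'$ have length $i+1$, and let $j \leq i$ be least with $t \rest (j+1) \notin T'$. On $Y_t$, identified with $Y_i \subseteq F$, set $p = e_{t \rest j}\, r_j$.
\item Suppose that $\eta_\delta$ does not run through $T'$, and let $j$ be least with $\eta_\delta \rest (j+1) \notin T'$. On $F_\delta$, identified with $F$, set $p = e_{\eta_\delta \rest j}\, r_j$.
\end{itemize}
These maps take values in $N_S(T')$. It remains to check that $p(e_{\eta_\delta}(y)) = p(y_\delta)$ for $\delta \in S$ and $y \in Y_i$. This is clear if $\eta_\delta$ runs through $T'$. Otherwise, let $j$ be as in the second case. If $i < j$ then both sides equal $e_{\eta_\delta}(y)$, because $r_j(y) = y$. If $i \geq j$ then the first case applies to $t = \eta_\delta \rest (i+1)$ with the same $j$, and both sides equal $e_{\eta_\delta \rest j}\, r_j(y)$.
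\end{proof}

\begin{lemma}
\label{in-class}
For all $S \subseteq E$ and $\lambda \geq \kappa$, the module $M_S = A \oplus N_S \oplus Q^{(\lambda)}$ belongs to $\K$ and has cardinality $\lambda$.
\end{lemma}
\begin{proof}
We have $|N_S| \leq \kappa$ and $Q \neq 0$, which gives the cardinality. For a finite $w \subseteq T \cup S$, let $T^w$ be the least subtree that contains $w \cap T$ and through which $\eta_\delta$ runs for all $\delta \in w \cap S$. No other $\eta_\delta$ runs through $T^w$. Set $N_w = N_S(T^w)$. These are direct summands of $N_S$ that increase with $w$, and their union is $N_S$. By Lemma \ref{building}, it is enough to prove $N_w \in \Add(Q)$, which we do by induction on $|w|$.

We have $N_\emptyset = 0$. Adding some $t \in T$ to $w$ adds the modules $Y_{t'}$ for the new nodes $t'$, and the sum is direct because $N_w \cap B = \bigoplus_{t' \in T^w} Y_{t'}$. Now add some $\delta \in S \setminus w$, and let $j$ be least with $\eta_\delta \rest (j+1) \notin T^w$. Then $N_{w \cup \{\delta\}} = N_w + F_\delta$ and $F = X_j \oplus \ker r_j$. The copy of $X_j$ in $F_\delta$ lies in $N_w$. The copy of $\ker r_j$ is killed by the retraction onto $N_w$ from Lemma \ref{retraction}. Hence $N_{w \cup \{\delta\}} \cong N_w \oplus \ker r_j \in \Add(Q)$.
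\end{proof}

To recover $S$ from $N_S$, we define for $\alpha < \kappa$
\[
N_{S,\alpha} = \sum_{t \in T_\alpha} Y_t + \sum_{\delta \in S \cap \alpha} F_\delta.
\]
This is a continuous chain of submodules of cardinality less than $\kappa$, with union $N_S$. Let $C$ be the club of those $\alpha < \kappa$ such that every $t_\xi$ with $\xi < \alpha$ takes its values below $\alpha$.

\begin{lemma}
\label{gamma}
For $\alpha \in C$, the module $N_{S,\alpha}$ is a direct summand of $N_S$ if and only if $\alpha \notin S$.
\end{lemma}
\begin{proof}
Since $\alpha \in C$, a ladder $\eta_\delta$ runs through $T_\alpha$ exactly when $\delta \leq \alpha$. So if $\alpha \notin S$ then $N_{S,\alpha} = N_S(T_\alpha)$, which is a direct summand by Lemma \ref{retraction}.

Suppose that $\alpha \in S$ and that $p: N_S \to N_{S,\alpha}$ is a retraction. Let $S' = S \setminus \{\alpha\}$, so that $e_{\eta_\alpha}(X) \subseteq N_{S,\alpha} \subseteq N_{S'}$. Let $T'$ be the least subtree through which $\eta_\alpha$ runs. Then $N_{S'}(T') = e_{\eta_\alpha}(X)$, so Lemma \ref{retraction} gives a retraction $q: N_{S'} \to e_{\eta_\alpha}(X)$. The restriction of $qp$ to $F_\alpha$ is a retraction onto the copy of $X$ in $F_\alpha$. This contradicts the choice of the bad chain.
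\end{proof}

\begin{proof}[Proof of Theorem \ref{many-models}]
Let $S, S' \subseteq E$ and let $f: M_S \to M_{S'}$ be an isomorphism. Closing off under $f$ and $f^{-1}$, we find $J \subseteq \lambda$ with $|J| = \kappa$ such that $f$ maps $A \oplus N_S \oplus Q^{(J)}$ onto $A \oplus N_{S'} \oplus Q^{(J)}$. So we may assume $\lambda = \kappa$. As $\kappa$ is regular and uncountable, there is a club of $\alpha < \kappa$ such that
\[
f\big(A \oplus N_{S,\alpha} \oplus Q^{(\alpha)}\big) = A \oplus N_{S',\alpha} \oplus Q^{(\alpha)}.
\]
The module $A \oplus N_{S,\alpha} \oplus Q^{(\alpha)}$ is a direct summand of $M_S$ exactly when $N_{S,\alpha}$ is a direct summand of $N_S$, and likewise for $S'$. By Lemma \ref{gamma}, $S$ and $S'$ agree on a club.

By Solovay's theorem, $E$ is the disjoint union of $\kappa$ stationary sets. The unions of subfamilies of these form $2^\kappa$ sets, no two of which agree on a club. They give pairwise non-isomorphic models of cardinality $\lambda$ by Lemma \ref{in-class}.
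\end{proof}

\section{Decomposing modules without bad chains}
\label{sec:decomposing}
This section provides the structure side of the dichotomy.

\begin{theo}
\label{structure}
If $\K$ has no bad chain then every $M \in \K$ has the form $A \oplus \bigoplus_{i \in I} V_i$, where $|A| \leq \chi$ and each $V_i$ has cardinality at most $\theta$ and a local endomorphism ring.
\end{theo}

The absence of bad chains in all of $\Add(Q)$ is one of the characterisations of modules with a perfect decomposition \cite{AS}. Our hypothesis only concerns modules of cardinality at most $\chi$, and the work lies in removing this bound.

\begin{lemma}
\label{directed}
If $F$ contains no bad chain then every directed union of direct summands of $F$ is a direct summand.
\end{lemma}
\begin{proof}
Suppose that $(Z_i)_{i < \gamma}$ is a well-ordered chain of direct summands whose union is not a direct summand, with $\gamma$ minimal. Then $\gamma$ is a limit ordinal, and by minimality $X_j = \sum_{i<j} Z_i$ is a direct summand for each $j < \gamma$. Restricting $(X_j)_{j < \gamma}$ to a closed cofinal set of order type $\operatorname{cf}(\gamma)$ that contains $0$ gives a bad chain. So the statement holds for well-ordered chains. The general case follows by induction on the cardinality of the index set, because an infinite directed set is the union of a well-ordered chain of directed subsets of smaller cardinality \cite[Lemma 1.6]{AR}.
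\end{proof}

For the next two lemmas, let $Q$ be a direct sum of modules of cardinality at most $\theta$, and assume that no $F \in \Add(Q)$ with $|F| \leq \chi$ contains a bad chain. Let $\cl$ be the class of modules $U$ such that for every submodule $X \subseteq U$ with $|X| \leq \theta$, the inclusion factors through some $D \in \Add(Q)$. We can always take $|D| \leq \theta$. Indeed, we may take $D$ to be a direct sum of modules of cardinality at most $\theta$, and then pass to a subsum that contains the image of $X$.

\begin{lemma}
\label{local}
Let $U \in \cl$ and let $W \subseteq U$ be $\theta^+$-pure.
\begin{enumerate}
\item Both $W$ and $U/W$ belong to $\cl$.
\item If $|U| \leq \chi$ then $U \in \Add(Q)$.
\item If $|U/W| \leq \chi$ then $U = W \oplus D$ for some $D \in \Add(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $X \subseteq W$ with $|X| \leq \theta$, and factor its inclusion into $U$ as $X \to D \xrightarrow{g} U$ with $D \in \Add(Q)$ and $|D| \leq \theta$. Composing with a map $g(D) \to W$ as in Definition \ref{pure}(b) gives a factorisation of $X \subseteq W$. If instead $X \subseteq U/W$, then lift $X$ to $U$ by Definition \ref{pure}(a), factor the lifting and project back.

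(ii) By recursion on the finite subsets $w \subseteq U$ we choose $D_w \in \Add(Q)$ with $|D_w| \leq \theta$ and maps $X_w \xrightarrow{f_w} D_w \xrightarrow{g_w} U$ whose composite is the inclusion. Here $X_w$ is the submodule generated by $w$ and by all $g_v(D_v)$ with $v \subsetneq w$. Let $F = \bigoplus_w D_w$, so that $F \in \Add(Q)$ and $|F| \leq \chi$. The $g_w$ give a surjection $g: F \to U$. Write $F_w = \bigoplus_{v \subsetneq w} D_v$ and
\[
Z_w = \{ x - f_w g(x) : x \in F_w \}.
\]
Then $F_w \oplus D_w = Z_w \oplus D_w$, so $Z_w$ is a direct summand of $F$. We also have
\[
F_w \cap \ker g \subseteq Z_w \subseteq \ker g.
\]
For $v \subsetneq w$ we have $Z_v \subseteq F_w \cap \ker g \subseteq Z_w$. If $U$ is infinite then the $F_w$ exhaust $F$, so $\ker g$ is the directed union of the $Z_w$. By Lemma \ref{directed} it is a direct summand, and so $U \in \Add(Q)$. If $U$ is finite then its identity factors through a member of $\Add(Q)$, and the conclusion is immediate.

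(iii) By (i) and (ii) we have $U/W \in \Add(Q)$. Apply Lemma \ref{pure-facts}(iii).
\end{proof}

\begin{lemma}
\label{global}
Let $U \in \cl$.
\begin{enumerate}
\item The union of a chain of $\theta^+$-pure submodules of $U$ is $\theta^+$-pure.
\item Every $\theta^+$-pure submodule of $U$ is a direct summand with a complement in $\Add(Q)$. In particular, $U \in \Add(Q)$.
\item The module $U$ is a direct sum of modules of cardinality at most $\theta$ with local endomorphism rings.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof ``pure'' means ``$\theta^+$-pure''.

(i) Let $W$ be the union of a chain $(W_i)_{i \in I}$ of pure submodules, and let $X \subseteq U$ be a submodule with $|X| \leq \theta$. Choose $J \subseteq I$ with $|J| \leq \theta$ and $X \cap W \subseteq \bigcup_{i \in J} W_i$. By Lemma \ref{closing} there is a pure $V \subseteq U$ with $X \subseteq V$ and $|V| \leq \chi$, such that $V \cap W_i$ is pure in $W_i$ for all $i \in J$. By Lemma \ref{pure-facts}(i), each of these $V \cap W_i$ is pure in $U$, and hence in $V$. So Lemma \ref{local} shows that $V \in \Add(Q)$ and that each $V \cap W_i$ is a direct summand of $V$. By Lemma \ref{directed} there is a retraction of $V$ onto $V \cap \bigcup_{i \in J} W_i$. Its restriction to $X$ takes values in $W$ and is the identity on $X \cap W$.

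(ii) Starting from a given pure submodule $W_0$, we build a continuous chain of pure submodules $W_\alpha$ until we reach $U$. Limit stages are covered by (i). If $W_\alpha \neq U$, Lemma \ref{closing} gives a nonzero pure submodule $W_{\alpha+1}/W_\alpha$ of $U/W_\alpha$ of cardinality at most $\chi$. Then $W_{\alpha+1}$ is pure in $U$ by Lemma \ref{pure-facts}(ii), and so it belongs to $\cl$. By Lemma \ref{local}(iii), $W_{\alpha+1} = W_\alpha \oplus D_\alpha$ with $D_\alpha \in \Add(Q)$. In the end we get $U = W_0 \oplus \bigoplus_\alpha D_\alpha$. For the last statement take $W_0 = 0$.

(iii) By (ii), every $U^{(\kappa)}$ lies in $\Add(Q) \subseteq \cl$. Direct summands are pure, so by (i) and (ii) the module $U^{(\kappa)}$ contains no bad chain. By Lemma \ref{directed} and Fact \ref{decomposition-facts}(iii), $U$ is a direct sum of modules with local endomorphism rings. These are indecomposable members of $\Add(Q)$, so they have cardinality at most $\theta$ by Fact \ref{decomposition-facts}(i).
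\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Take $A \subseteq M$ as in Lemma \ref{base} and set $Q = Q_A$. As $\K$ has no bad chain, the two preceding lemmas apply to $Q$. Lemma \ref{base} shows that $M/A \in \cl$. By Lemma \ref{global}(iii), $M/A$ is a direct sum of modules $V_i$ of the required kind. Since $A$ is $\theta^+$-pure, Lemma \ref{pure-facts}(iii) gives $M \cong A \oplus M/A$.
\end{proof}

\section{Attaching cells to presheaves}
\label{sec:presheaves}
Let $\cc$ be a small locally linearly preordered category. As in \cite{CFKMR}, a presheaf is a functor $\cc \to \Set$, viewed as a many-sorted unary algebra, and $\gen{a}$ is the subpresheaf generated by $a$. In this section $\K$ is an AEC of presheaves on $\cc$, and Convention \ref{cardinals} remains in force.

\begin{theo}
\label{presheaf-categoricity}
If $\K$ is categorical in some $\lambda > \chi$ then it is categorical in every $\kappa > \chi$.
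\end{theo}

The assumption on $\cc$ implies that for all $b, c \in \gen{a}$ we have $b \in \gen{c}$ or $c \in \gen{b}$. For a subpresheaf $A \subseteq M$ and $a, b \in M \setminus A$, write $a \sim_A b$ if $\gen{a} \cap \gen{b} \not\subseteq A$. This is an equivalence relation: witnesses to $a \sim_A b$ and $b \sim_A c$ both lie in $\gen{b}$, so one of them is generated by the other, and that one witnesses $a \sim_A c$. It is the relation of being connected outside $A$ from \cite[Definition 4.3 and Lemma 4.5]{CFKMR}, which goes back to Mustafin \cite{Mu}.

If $a \sim_A b$ then $\gen{a} \cap A = \gen{b} \cap A$. Indeed, let $c$ be a witness and let $x \in \gen{a} \cap A$. Then $c \notin \gen{x}$, so $x \in \gen{c} \subseteq \gen{b}$.

\begin{defi}
A \emph{cell} is a presheaf $P$ with a proper subpresheaf $D$, its \emph{boundary}, such that $D \subsetneq \gen{a} \cap \gen{b}$ for all $a, b \in P \setminus D$. In particular $|D| \leq \mu$. Two cells $P$ and $P'$ are \emph{isomorphic} if they have the same boundary $D$ and are isomorphic over $D$. They are \emph{equivalent} if they have the same boundary and $(P,d) \equiv_\beta (P',d)$, where $d$ enumerates it. If $D \subseteq A$ then \emph{attaching} $P$ to $A$ means forming the pushout of $A \supseteq D \subseteq P$.
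\end{defi}

Each $\sim_A$-class generates a cell $P \subseteq M$ with boundary $P \cap A$. We call these the \emph{cells of $M$ over $A$}. The presheaf $M$ is obtained by attaching them to $A$. Conversely, if we attach a family of cells to $A$ then these are the cells of the result over $A$.

A subpresheaf $P' \prec_\beta P$ that properly contains the boundary of a cell $P$ is a cell equivalent to $P$. So by Lemma \ref{closing} every cell is equivalent to one of cardinality at most $\theta$. If $|P| > \chi$ then $P$ is also equivalent to a cell of cardinality exactly $\chi$.

\begin{lemma}
\label{cells-equivalent}
Let $A$ be a subpresheaf of both $M$ and $M'$. Suppose that each equivalence class of cells either occurs more than $\mu$ times among the cells over $A$ of each of $M$ and $M'$, or occurs in neither. Then $M \equiv_\beta M'$.
\end{lemma}
\begin{proof}
Consider an injective matching $P \mapsto P'$ of at most $\mu$ cells of $M$ with equivalent cells of $M'$, and short tuples $c$ in $M$ and $c'$ in $M'$ with the following properties.
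\begin{itemize}
\item Corresponding entries are either the same element of $A$, or lie in $P \setminus A$ and $P' \setminus A$ for a matched pair of cells.
\item For each matched pair we have $(P, d c_P) \equiv_\gamma (P', d c'_P)$. Here $d$ enumerates the boundary, and $c_P$ and $c'_P$ list the entries in $P \setminus A$ and $P' \setminus A$.
\end{itemize}
We show $(M,c) \equiv_\gamma (M',c')$ by induction on $\gamma \leq \beta$. An atomic formula has the form $f \cdot x = g \cdot y$. For entries in the same cell it is preserved by the second property. For other entries it can only hold with a value in $A$, and values in $A$ are preserved because $d$ is fixed. Given a further short tuple on either side, extend the matching to the cells that it meets outside $A$. This is possible by the assumption on multiplicities. Then answer in each cell separately, and answer elements of $A$ by themselves.
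\end{proof}

\begin{lemma}
\label{cells-repeat}
Every presheaf $M$ has a subpresheaf $A$ with $|A| \leq \chi$ such that each cell of $M$ over $A$ is equivalent to more than $\chi$ cells of $M$ over $A$.
\end{lemma}
\begin{proof}
Let $D \subseteq M$ be a subpresheaf with $|D| \leq \mu$. The cells of $M$ over $D$ with boundary $D$ fall into at most $\theta$ equivalence classes. Let $g(D)$ consist of one element of $P \setminus D$ for each such cell $P$ whose class has at most $\chi$ members. By Lemma \ref{closing} there is $A$ of cardinality at most $\chi$ that meets this condition.

If $a \notin A$ and $\gen{a} \cap A = D$, then $\gen{a} \cap \gen{b}$ is contained in $A$ if and only if it is contained in $D$. So $a$ has the same class under $\sim_A$ and under $\sim_D$. It follows that, for $D \subseteq A$, the cells of $M$ over $A$ with boundary $D$ are exactly the cells $P$ of $M$ over $D$ with boundary $D$ such that $P \cap A = D$. By the choice of $g$, any such $P$ is equivalent to more than $\chi$ cells of $M$ over $D$. At most $\chi$ of these meet $A \setminus D$, and the others are cells of $M$ over $A$.
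\end{proof}

\begin{proof}[Proof of Theorem \ref{presheaf-categoricity}]
Write $B + \nu P$ for the result of attaching $\nu$ copies of the cell $P$ to $B$. We use the following observation. Let $f$ be an isomorphism between two presheaves, each obtained from a base of cardinality at most $\chi$ by attaching $\lambda$ cells of cardinality at most $\chi$. Closing off under $f$ and $f^{-1}$, we can move exactly $\chi$ cells into each base so that $f$ maps the first base onto the second. Then $f$ maps the remaining cells onto the remaining cells.

Let $M \in \K$ have cardinality $\kappa > \chi$, and take $A$ as in Lemma \ref{cells-repeat}. The cells of $M$ over $A$ fall into at most $\chi^\mu \cdot \theta = \chi$ equivalence classes. For each class, attach to $A$ exactly $\chi$ copies of an equivalent cell of cardinality at most $\theta$, and call the result $B$. Let $P_1$ and $P_2$ be cells of cardinality at most $\chi$, each equivalent to some cell of $M$ over $A$. By Lemma \ref{cells-equivalent}, both $B + \lambda P_1$ and $B + \lambda P_1 + \lambda P_2$ belong to $\K$. They have cardinality $\lambda$, so they are isomorphic. Apply the observation. In the first presheaf the remaining cells are pairwise isomorphic, so the same is true in the second. Hence $P_1$ and $P_2$ are isomorphic.

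In particular, $M$ has no cell over $A$ of cardinality greater than $\chi$, since that would provide $P_1$ and $P_2$ of different cardinalities. So all cells of $M$ over $A$ are isomorphic, and $M \cong A + \kappa P$ with $|P| \leq \chi$. By Lemma \ref{cells-equivalent}, $A + \nu P \in \K$ for all $\nu > \chi$. Applying this to the model of cardinality $\lambda$, we see that $\K$ has models in all cardinals above $\chi$.

Finally, let $M' \cong A' + \kappa P'$ be another model of cardinality $\kappa$, written in the same way. Then $A + \lambda P \cong A' + \lambda P'$. The observation gives an isomorphism $A + \chi P \to A' + \chi P'$ that extends to map one further copy of $P$ onto a further copy of $P'$. Using this extension on each of $\kappa$ copies, we get $M \cong M'$.
\end{proof}

\section{Classification of abstract elementary classes of modules}
\label{sec:classification}
We can now put the two sides of the dichotomy together and derive the results from the introduction. Recall that $\theta = \beth_{\beta+1}(\mu)$ and $\chi = 2^\theta$, where $\beta$ is a rank for $\K$.

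\begin{theo}
\label{gap}
The following are equivalent for an AEC of modules $\K$.
\begin{enumerate}
\item Every $M \in \K$ is the direct sum of a module of cardinality at most $\chi$ and of modules of cardinality at most $\theta$ with local endomorphism rings.
\item We have $I(\K,\aleph_\alpha) \leq (|\alpha|+2)^\chi$ for every ordinal $\alpha$.
\item There are $\lambda \geq \kappa > \chi^+$, with $\kappa$ regular, such that $I(\K,\lambda) < 2^\kappa$.
\item The class $\K$ has no bad chain.
\end{enumerate}
\end{theo}
\begin{proof}
(i) $\Rightarrow$ (ii). Up to isomorphism there are at most $2^\chi$ modules of cardinality at most $\chi$, and at most $\chi$ of cardinality at most $\theta$. In a model of cardinality $\aleph_\alpha$, each of the latter has at most $|\alpha| + \aleph_0$ possible multiplicities.

(ii) $\Rightarrow$ (iii). Take $\lambda = \kappa = (2^\chi)^+ = \aleph_\alpha$. Then $|\alpha| \leq 2^\chi$, so $I(\K,\lambda) \leq 2^\chi$.

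The implications (iii) $\Rightarrow$ (iv) and (iv) $\Rightarrow$ (i) are Theorems \ref{many-models} and \ref{structure}.
\end{proof}

Since $I(\K,\lambda) \leq 2^\lambda$ for all $\lambda \geq \mu$, this proves Theorem \ref{gap-simplified}. We next describe the models in the structure case. Let $\cv$ be a set of representatives of the modules of cardinality at most $\theta$ with local endomorphism rings, so $|\cv| \leq \chi$.

\begin{defi}
A \emph{pattern} is a pair $(A,D)$, where $D \subseteq \cv$ is nonempty and $A$ is a module, considered up to isomorphism, such that $|A| \leq \chi$ and $A \cong A \oplus \bigoplus_{V \in D} V^{(\chi)}$.
\end{defi}

\begin{theo}
\label{invariants}
Suppose that the conditions of Theorem \ref{gap} hold. Then there is a set $\Pi$ of patterns such that the members of $\K$ of cardinality greater than $\chi$ are, up to isomorphism, exactly the modules
\[
A \oplus \bigoplus_{V \in D} V^{(\kappa_V)} \qquad \text{with } (A,D) \in \Pi \text{ and all } \kappa_V > \chi.
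\]
Such a module has cardinality $\sup_{V \in D} \kappa_V$, and its isomorphism type determines $(A,D)$ and $(\kappa_V)_{V \in D}$.
\end{theo}
\begin{proof}
Decompose a model of cardinality greater than $\chi$ as in Theorem \ref{gap}(i). Let $D$ be the set of $V \in \cv$ that occur more than $\chi$ times. Move all other summands, and $\chi$ copies of each $V \in D$, into the first summand. This gives the displayed form for some pattern. Let $\Pi$ be the set of patterns that arise. By Lemma \ref{bf}(iii), every choice of multiplicities $\kappa_V > \chi$ for a pattern in $\Pi$ gives a member of $\K$.

Now let $f$ be an isomorphism between two such modules, with patterns $(A,D)$ and $(A',D')$. Closing off under $f$ and $f^{-1}$, we can add at most $\chi$ of the displayed indecomposable summands to each of $A$ and $A'$ so that $f$ maps the first enlarged module onto the second. By the definition of a pattern, $A \cong A'$. The quotients by the enlarged modules are also isomorphic, and the multiplicities in them are unchanged. Fact \ref{decomposition-facts}(ii) shows that $D = D'$ and that the multiplicities agree.
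\end{proof}

\begin{repeated-theorem}[Theorem \ref{categoricity}]
Let $\K$ be an AEC of modules, or an AEC of presheaves on a small locally linearly preordered category. If $\K$ is categorical in some $\lambda \geq h(\LS(\K))$ then it is categorical in every $\lambda \geq h(\LS(\K))$.
\end{repeated-theorem}
\begin{proof}
We prove the stronger statement that categoricity in some $\lambda > \chi^+$ implies categoricity in every cardinal above $\chi$. For presheaves this follows from Theorem \ref{presheaf-categoricity}. For modules, condition (iii) of Theorem \ref{gap} holds with $\kappa = \chi^{++}$, so Theorem \ref{invariants} applies. Every $(A,D) \in \Pi$ contributes a model of cardinality $\lambda$. If $|D| \geq 2$ it contributes at least two, because one multiplicity can be either $\chi^+$ or $\lambda$ while the others are $\lambda$. So $\Pi$ consists of a single pattern $(A,\{V\})$. For each $\kappa > \chi$, the only model of cardinality $\kappa$ is then $A \oplus V^{(\kappa)}$.
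\end{proof}

\begin{coro}
Let $\K$ be an AEC of modules. Then $I(\K,\lambda) \leq I(\K,\lambda')$ whenever $h(\mu) \leq \lambda < \lambda'$. If the conditions of Theorem \ref{gap} hold then for $\lambda \geq h(\mu)$ we have
\[
I(\K,\lambda) = \big|\{ (A,D) \in \Pi : |D| = 1 \}\big| + \sum_{(A,D) \in \Pi,\ |D| \geq 2} n(\lambda)^{|D|},
\]
where $n(\lambda)$ is the number of cardinals $\kappa$ with $\chi < \kappa \leq \lambda$.
\end{coro}
\begin{proof}
As $h(\mu)$ is a limit cardinal, $n(\lambda)$ is infinite. So the number of families $(\kappa_V)_{V \in D}$ of cardinals above $\chi$ with supremum $\lambda$ is $1$ if $|D| = 1$ and is $n(\lambda)^{|D|}$ otherwise. The formula follows from Theorem \ref{invariants}, and it is non-decreasing in $\lambda$. If the conditions of Theorem \ref{gap} fail then $I(\K,\lambda) \leq 2^{\lambda^+} \leq I(\K,\lambda')$.
\end{proof}

\begin{exams}
\label{thresholds}
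The threshold improves when a smaller rank is available.
\begin{enumerate}[label=(\arabic*)]
\item Let $\psi$ be a sentence of $L_{\omega_1,\omega}$ in the signature of modules over a countable ring, all of whose models are modules. Its models form an AEC with $\mu = \aleph_0$, ordered by elementarity for a countable fragment containing $\psi$. Any bound $\beta < \omega_1$ on the quantifier ranks in that fragment is a rank. So $\chi < \beth_{\omega_1}$, and if $\psi$ is categorical in one cardinal $\lambda \geq \beth_{\omega_1}$ then it is categorical in all of them. The same holds for presheaves on a countable locally linearly preordered category, for example for sets with one unary function.
\item Suppose that $\lek$ is purity or inclusion. Then $A \subseteq B \subseteq C$ and $A \lek C$ imply $A \lek B$ for $B \in \K$. So \eqref{rho} holds with $\rho = 1$, and $\beta = 4$ is a rank. All our results then hold with $\chi = \beth_6(\LS(\K))$.
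\end{enumerate}
\end{exams}

For our last application we recall the definition of stability. Given $M \in \K$, consider the pairs $(N,a)$ with $M \lek N$ and $a \in N$. A \emph{Galois type} over $M$ is a class of the least equivalence relation that identifies $(N,a)$ with $(N',f(a))$ whenever $f: N \to N'$ is an embedding over $M$ with $f(N) \lek N'$. The class $\K$ is \emph{stable in $\lambda$} if there are at most $\lambda$ Galois types over each model of cardinality $\lambda$. It is \emph{stable} if it is stable in some $\lambda \geq \LS(\K)$.

\begin{repeated-theorem}[Corollary \ref{stability}]
Let $\K$ be an AEC of modules whose strong substructure relation is purity. If $\K$ is closed under finite direct sums then it is stable.
\end{repeated-theorem}
\begin{proof}
We prove stability in every $\lambda$ with $\lambda^\chi = \lambda \geq \mu$. Let $|M| = \lambda$, $M \lek N$ and $a \in N$. By Lemma \ref{closing} there is $N_0 \prec_\beta N$ with $a \in N_0$ and $|N_0| \leq \chi$, such that $M_0 = M \cap N_0$ is $\theta^+$-pure in $M$ and $M_0 \prec_\beta M$. We can also arrange that the image of $N_0$ in $N/M$ is pure, by lifting the corresponding condition from $N/M$ to $N$. Then $M_0, N_0 \in \K$, and $P = M + N_0$ is pure in $N$.

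The kernel of the sum map $M \oplus N_0 \to P$ is $\Delta = \{(m,-m) : m \in M_0\}$. It is $\theta^+$-pure in $M \oplus N_0$. Indeed, Definition \ref{pure}(b) is witnessed by the maps $(m,n) \mapsto (r(m), -r(m))$, where $r$ is a witness for $M_0 \subseteq M$. By Theorem \ref{splitting}, $M \oplus N_0 \equiv_\beta P \oplus M_0$. Hence $P \oplus M_0 \in \K$.

Both $N$ and $P \oplus M_0$ are pure in $N \oplus M_0 \in \K$. So $(N,a)$ and $(P \oplus M_0, a)$ have the same Galois type over $M$. As $P$ is the pushout of $M \supseteq M_0 \subseteq N_0$, the latter pair is determined over $M$ by the subset $M_0 \subseteq M$ and the isomorphism type of $(N_0,a)$ over $M_0$. There are at most $\lambda^\chi \cdot 2^\chi = \lambda$ possibilities.
\end{proof}

We end with two questions. The first is about the cardinals at which Theorem \ref{gap-simplified} only gives a lower bound.
\begin{question}
\label{singular}
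If an AEC of modules has a bad chain, does it have $2^\lambda$ models in every singular cardinal $\lambda > \chi$?
\end{question}
Our proofs for modules and for presheaves are parallel but separate. Cofibrant generation of pure monomorphisms is a natural candidate for a common hypothesis.
\begin{question}
Does Theorem \ref{categoricity} hold for the AECs in every many-sorted variety whose pure monomorphisms are cofibrantly generated?
\end{question}

\end{document}
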